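\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\newcommand{\e}{\mathrm{e}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\vect}[1]{\boldsymbol{#1}}
\newcommand{\Rv}{R_{\mathsf{vir}}}
\newcommand{\RM}{R_{\mathsf{May}}}
\newcommand{\rM}{\rho_{\mathsf{May}}}

\title[The virial expansion beyond the activity expansion]{Convergence of the virial expansion\\ beyond the activity expansion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For non-negative pair potentials, the density expansions of the chemical potential and of all correlation functions are shown to converge absolutely when $\sup_x\int |f(x,y)|\rho(\dd y)\leq 1/2$. For homogeneous systems this raises Groeneveld's bound $0.23196/C$ on the radius of convergence to $1/(2C)$; no constant above $0.63$ is possible. It follows that for every homogeneous repulsive system the virial expansion converges at densities beyond the reach of the activity expansion, as had been conjectured. In addition, Penrose's tree-graph inequality is extended to $2$-connected graphs. Hence the Koteck\'y-Preiss condition, imposed on the density, suffices for convergence.

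\medskip
\noindent\emph{Keywords}: virial expansion; cluster expansions; $2$-connected graphs; tree-graph inequality; Gibbs point processes.

\medskip
\noindent\emph{Mathematics Subject Classification (2020)}: 82B05; 82B21; 05A15.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A dilute classical gas can be described by power series in the activity $z$, whose coefficients are sums over connected graphs, or in the density $\rho$, whose coefficients are sums over $2$-connected graphs. Series of the first kind are well understood. For non-negative potentials, Penrose's inequality~\cite{penrose} bounds connected graphs by trees. This yields the Koteck\'y-Preiss criterion~\cite{kp,ueltschi} and convergence for $|z|\leq 1/(\e C)$, where $C$ is the $L^1$-norm of Mayer's $f$-function. A comparable estimate for $2$-connected graphs has been lacking, see~\cite[Section 3.6]{procacci}.

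Nevertheless the virial expansion of a repulsive gas is expected to be the better of the two. The conjecture goes back to Groeneveld~\cite{groeneveld}. In the form given by Jansen~\cite[Appendix A]{jansen}, it says that the virial series still converges beyond the densities attained in the domain of convergence of the activity series. It was known for a few special models, among them hard rods and hard hexagons; see the references in~\cite{jansen}.

The general lower bounds on the radius of convergence are too small to decide the question. Lebowitz and Penrose~\cite{lp} obtained $0.14477/C$ and Groeneveld~\cite{groeneveld} obtained $0.23196/C$, see also Ramawadh and Tate~\cite{rt}. Groeneveld further stated the value $0.27846/C$, which is discussed in~\cite{bm,jansen}. Nguyen and Fern\'andez~\cite{nf} gave a refinement that depends on the potential; it yields $0.3002/C$ for hard disks and $1/(3C)$ for hard rods. Recent work of Scola~\cite{scola} in the canonical ensemble gives $0.1794/C$. For inhomogeneous systems there are the criterion of Jansen, Kuna and Tsagkarogiannis~\cite{jkt} and Jansen's abstract criterion~\cite[Theorem 3]{jansen}.

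In this article we prove convergence up to $1/(2C)$, in the inhomogeneous setting of~\cite{jansen} (Theorem~\ref{thm:main}). We also prove a tree-graph inequality for $2$-connected graphs (Theorem~\ref{thm:tree}). The constant $1/2$ is exactly what the conjecture requires, because the activity expansion never reaches densities above $1/(2C)$. Thus the conjecture holds for all homogeneous systems (Theorem~\ref{thm:conj}). The stronger assertion that the virial series has the larger \emph{radius} of convergence is true in high dimension, but false for general homogeneous systems (Theorem~\ref{thm:radii}).

The proofs switch on the interaction of one particle gradually. This is Kirkwood's coupling parameter method, and recursions of this kind at fixed activity are used by Meeron~\cite{meeron} and by Michelen and Perkins~\cite{mp}. As in~\cite{groeneveld,jansen}, we eliminate the activity. What is new is the way the resulting recursion is estimated. Theorem~\ref{thm:main} exploits a symmetry between its two arguments, and Theorem~\ref{thm:tree} bounds oscillations instead of absolute values.

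Section~\ref{sec:results} states the results and compares them with earlier criteria. The recurrence relation is derived in Section~\ref{sec:recurrence} and the convergence theorems are proven in Section~\ref{sec:proofs}. Section~\ref{sec:homogeneous} treats homogeneous systems. Appendix~\ref{app:gibbs} shows that under our conditions the series are the correlation functions of a Gibbs measure, which answers in this domain a question left open in~\cite{jansen}.

\section{Main results}\label{sec:results}

We follow the notation of~\cite{jansen}. Let $(\X,\mathcal X)$ be a measurable space; all measures on it are $\sigma$-finite. The pair potential $v:\X^2\to[0,\infty]$ is symmetric and measurable. Negative values are allowed only in Theorem~\ref{thm:attractive}. Put $f=\e^{-v}-1$ and $H(x_1,\dots,x_s)=\sum_{i<j}v(x_i,x_j)$. A graph $G$ on $[n]=\{1,\dots,n\}$ has weight
\[
 w(G;x_1,\dots,x_n)=\prod_{\{i,j\}\in E(G)}f(x_i,x_j).
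\]
Let $\varphi_n^{\mathsf T}$ be the sum of the weights of the connected graphs on $[n]$, and $D_n$ the sum over the $2$-connected graphs. A single edge counts as $2$-connected. Let $\psi(x_1,\dots,x_s;y_1,\dots,y_n)$ be the sum over the graphs with $s$ white and $n$ black vertices in which every black vertex is joined by a path to a white one, and remains so when any other vertex is deleted. The series of interest are
\begin{align*}
 d(x;\rho)&=\sum_{n=1}^\infty\frac1{n!}\int_{\X^n}D_{n+1}(x,\vect y)\,\rho^n(\dd\vect y),\\
 g(x_1,\dots,x_s;\rho)&=\sum_{n=0}^\infty\frac1{n!}\int_{\X^n}\psi(x_1,\dots,x_s;\vect y)\,\rho^n(\dd\vect y).
\end{align*}
Formally, the gas with density profile $\rho$ has activity $\e^{-d(x;\rho)}\rho(\dd x)$ and factorial moment measures $g\,\rho^s$. We write $\bar d$ and $\bar g$ for the same series with absolute values around the integrands.

\begin{theorem}\label{thm:main}
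Suppose that
\begin{equation}\label{eq:half}
 c(x):=\int_\X|f(x,y)|\,\rho(\dd y)\leq\frac12\qquad(x\in\X).
\end{equation}
Then for all $s\in\N$ and $x,x_1,\dots,x_s\in\X$,
\[
 \bar d(x;\rho)\leq-\log\bigl(1-c(x)\bigr),\qquad
 \bar g(x_1,\dots,x_s;\rho)\leq\e^{-H(x_1,\dots,x_s)}\prod_{i=2}^s\frac1{1-c(x_i)}.
\]
\end{theorem}

\noindent Both bounds are attained, and the bound on $\bar g$ becomes false if $1/2$ is replaced by any larger number. An example follows the proof.

Condition~\eqref{eq:half} is not suited to mixtures of objects of very different sizes. These are covered by the next theorem. Let $\mathcal T_n^*$ be the set of trees on $[n]$ in which the vertex $1$ has degree one.

\begin{theorem}[Tree-graph inequality]\label{thm:tree}
For all $n\geq2$ and $x_1,\dots,x_n\in\X$,
\begin{equation}\label{eq:tree}
 |D_n(x_1,\dots,x_n)|\leq\sum_{T\in\mathcal T_n^*}\ \prod_{\{i,j\}\in E(T)}|f(x_i,x_j)|.
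\end{equation}
If a measurable function $a:\X\to\R_+$ satisfies
\begin{equation}\label{eq:kp}
 \int_\X|f(x,y)|\,\e^{a(y)}\rho(\dd y)\leq a(x)\qquad(x\in\X),
\end{equation}
then $\bar d(x;\rho)\leq a(x)$ and $\bar g(x_1,\dots,x_s;\rho)\leq\e^{-H(x_1,\dots,x_s)}\prod_{i=2}^s\e^{a(x_i)}$.
\end{theorem}

\noindent The criterion of~\cite{jkt}, recalled in~\cite[Theorem 1]{jansen}, has $\e^{2a(y)}$ in place of $\e^{a(y)}$. Condition~\eqref{eq:kp} is the Koteck\'y-Preiss condition for activity expansions, with no loss. Attractive tails outside a hard core can be included. Write $v_\pm=\max(\pm v,0)$.

\begin{theorem}\label{thm:attractive}
Let $v$ take values in $\R\cup\{\infty\}$. Suppose that for some measurable $B:\X\to\R_+$ we have $\sum_{i=1}^kv_-(x_i,y)\leq B(y)$ whenever $H(x_1,\dots,x_k,y)<\infty$. Then Theorem~\ref{thm:tree} holds with $|f(x,y)|$ replaced by $(1-\e^{-|v(x,y)|})\e^{B(y)}$, the edges in~\eqref{eq:tree} being oriented away from the vertex $1$.
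\end{theorem}

We return to $v\geq0$. Call the system \emph{homogeneous} if $\X$ carries a measure $\lambda$ and a transitive group of measurable bijections that preserve $\lambda$ and $v$, and if
\[
 C:=\int_\X|f(x,y)|\,\lambda(\dd y)\in(0,\infty).
\]
This includes translationally invariant potentials in $\R^\nu$ and $\mathbb Z^\nu$, and rigid bodies that are free to rotate. For scalar $z$ and $\rho$, the power series
\[
 \rho(z)=\sum_{n=0}^\infty\frac{z^{n+1}}{n!}\int_{\X^n}\varphi^{\mathsf T}_{n+1}(x,\vect y)\,\lambda^n(\dd\vect y),\qquad d(\rho)=d(x;\rho\lambda)
\]
do not depend on $x$. Let $\RM$ and $\Rv$ be their radii of convergence. These are also the radii of the Mayer and virial series of the pressure. Put $\rM=\sup_{0<z<\RM}\rho(z)$.

\begin{theorem}\label{thm:conj}
Every homogeneous system satisfies
\[
 \rM\leq\frac1{2C}\leq\Rv\qquad\text{and}\qquad\rM<\Rv.
\]
The inequality $\rM\leq 1/(2C)$ is strict unless $\rho(z)=z/(1+Cz)$.
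\end{theorem}

\noindent Since $\rM\leq\RM$, one may ask whether even $\Rv\geq\RM$. This stronger statement is also referred to as Groeneveld's conjecture.

\begin{theorem}\label{thm:radii}
\textup{(a)} There is $\nu_0$ such that $\Rv>\RM$ for all $\nu\geq\nu_0$ and all translationally invariant potentials $v\geq0$ in $\R^\nu$ with $0<C<\infty$.

\textup{(b)} There is a homogeneous system with $\Rv<0.63/C$ and $\RM=(\log2)/C$. In particular $\Rv<\RM$.
\end{theorem}

Let us compare with the main theorem of~\cite{jansen}. Its hypothesis is the existence of a weight function $m:\sqcup_s\X^s\to\R_+$ that satisfies a system of inequalities of Kirkwood-Salsburg type. Particular choices of $m$ give the bounds of Lebowitz-Penrose, Groeneveld ($0.23196/C$) and Nguyen-Fern\'andez. In $\R^\nu$, no choice goes beyond Theorem~\ref{thm:main}.

\begin{prop}\label{prop:compare}
Let $v\geq0$ be translationally invariant in $\R^\nu$ and let $\rho>0$ be constant. If some $m$ satisfies the hypothesis of \cite[Theorem 3]{jansen}, then $C\rho\leq1/2$.
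\end{prop}

\noindent On other spaces that criterion can be better than ours; it is exact for a single site with a hard core. It also applies to general stable potentials, which we do not treat.

Three questions remain open. The largest constant in~\eqref{eq:half} that guarantees mere convergence lies in $[0.5,0.63)$, and we do not determine it. We do not know whether $\nu_0=1$. Finally, we have no analogue of Theorem~\ref{thm:conj} for inhomogeneous activities outside the Koteck\'y-Preiss domain.

\section{A recurrence relation for density expansions}\label{sec:recurrence}

We use formal power series in a measure as in~\cite[Appendix A]{jkt}. A series $F=\sum_{n\geq0}\frac1{n!}\int F_n\,\dd\rho^n$ is a sequence of symmetric measurable functions $F_n:\X^n\to\R$. Products and integrals are defined by
\begin{align*}
 (FG)_n(\vect y)&=\sum_{J\subset[n]}F_{\#J}(\vect y_J)\,G_{n-\#J}(\vect y_{[n]\setminus J}),\\
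 \Bigl(\int_\X F^{y}\rho(\dd y)\Bigr)_n(\vect y)&=\sum_{j=1}^nF^{y_j}_{n-1}(\vect y_{[n]\setminus\{j\}}).
\end{align*}
All identities in this section hold coefficient by coefficient and involve no convergence. For measurable $\theta:\X\to\R_+$ let
\[
 \Xi_z(\theta)=\sum_{n=0}^\infty\frac1{n!}\int_{\X^n}\e^{-H(\vect y)}\prod_{i=1}^n\theta(y_i)\,z^n(\dd\vect y).
\]
Let $\Xi(\theta)$ be the series in $\rho$ obtained by substituting $z(\dd y)=\e^{-d(y;\rho)}\rho(\dd y)$. Put
\[
 \theta_{x,t}(y)=1+tf(x,y)\quad(0\leq t\leq1),\qquad\theta_x=\theta_{x,1}=\e^{-v(x,\cdot)}.
\]
The only fact about the graphs in $d$ and $g$ that we need is the classical identity
\begin{equation}\label{eq:mayer}
 \e^{-H(x_1,\dots,x_s)}\,\frac{\Xi(\theta_{x_1}\cdots\theta_{x_s})}{\Xi(1)}=g(x_1,\dots,x_s;\rho)\prod_{i=1}^s\e^{d(x_i;\rho)},
\end{equation}
see~\cite{stell} or~\cite[Section 6 and Appendix A]{jansen}. For $s=1$ it reads $\Xi(\theta_x)/\Xi(1)=\e^{d(x;\rho)}$. Our basic object is
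\[
 L(\theta,\theta')=\log\frac{\Xi(\theta\theta')\,\Xi(1)}{\Xi(\theta)\,\Xi(\theta')}.
\]
This series has no constant term and is \emph{symmetric} in $\theta$ and $\theta'$. From~\eqref{eq:mayer} and a telescoping product we get
\begin{equation}\label{eq:dg}
\begin{aligned}
 d(x;\rho)&=-L(\theta_x,0),\\
 g(x_1,\dots,x_s;\rho)&=\e^{-H(x_1,\dots,x_s)}\prod_{i=2}^s\exp L(\theta_{x_i},\theta_{x_1}\cdots\theta_{x_{i-1}}).
\end{aligned}
\end{equation}

\begin{prop}\label{prop:rec}
For all $x\in\X$, $t\in[0,1]$ and $\theta$, we have
\[
 L(\theta_{x,t},\theta)=W_{x,t}(1)-W_{x,t}(\theta),
\]
where
\[
 W_{x,t}(\theta)=\int_0^t\dd u\int_\X|f(x,y)|\,\theta(y)\,\e^{L(\theta_y,\,\theta_{x,u}\theta)}\rho(\dd y).
\]
\end{prop}

\begin{proof}
The product rule and $\e^{-H(y,y_1,\dots,y_n)}=\e^{-H(y_1,\dots,y_n)}\prod_i\theta_y(y_i)$ give
\begin{equation}\label{eq:derivative}
 \frac{\dd}{\dd u}\Xi_z(\theta_{x,u}\theta)=\int_\X\partial_u\theta_{x,u}(y)\,\theta(y)\,\Xi_z(\theta_y\theta_{x,u}\theta)\,z(\dd y),
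\end{equation}
with $\partial_u\theta_{x,u}(y)=-|f(x,y)|$. Substitute $z(\dd y)=\rho(\dd y)\,\Xi(1)/\Xi(\theta_y)$, divide by $\Xi(\theta_{x,u}\theta)$ and integrate over $u$. The result is
\[
 \log\Xi(\theta_{x,t}\theta)-\log\Xi(\theta)=-W_{x,t}(\theta).
\]
Now subtract the same identity for $\theta=1$.
\end{proof}

\section{Inductive proofs of convergence}\label{sec:proofs}

Let $\Theta$ be the set of measurable functions $\theta:\X\to[0,1]$. It contains every $\theta_{x,t}$ and is closed under products. Given a measure $\rho$, put
\[
 \|F\|_N=\sum_{n=0}^N\frac1{n!}\int_{\X^n}|F_n|\,\dd\rho^n.
\]
These seminorms are submultiplicative, so $\|\e^F-1\|_N\leq\e^{\|F\|_N}-1$. Moreover
\begin{equation}\label{eq:shift}
 \Bigl\|\int_\X F^y\rho(\dd y)\Bigr\|_{N+1}\leq\int_\X\|F^y\|_N\,\rho(\dd y).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We show by induction on $N$ that
\begin{equation}\label{eq:induction}
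 \|L(\theta_{x,t},\theta)\|_N\leq-\log\bigl(1-t\,c(x)\bigr)\qquad(x\in\X,\ t\in[0,1],\ \theta\in\Theta).
\end{equation}
For $N=0$ the left side vanishes. Assume~\eqref{eq:induction} for some $N$. By Proposition~\ref{prop:rec} and the symmetry of $L$,
\[
 L(\theta_{x,t},\theta)=\int_0^t\dd u\int_\X|f(x,y)|\,F^{u,y}\rho(\dd y)
\]
with
\[
 F^{u,y}=\bigl(\e^{L(\theta_{x,u},\,\theta_y)}-1\bigr)+\bigl(1-\theta(y)\bigr)-\theta(y)\bigl(\e^{L(\theta_y,\,\theta_{x,u}\theta)}-1\bigr).
\]
Apply the induction hypothesis at $(x,u)$ to the first term and at $(y,1)$ to the last term. Since $c(y)\leq1/2$, we obtain
\[
 \|F^{u,y}\|_N\leq\Bigl(\frac1{1-u\,c(x)}-1\Bigr)+1-\theta(y)+\theta(y)\frac{c(y)}{1-c(y)}\leq\frac1{1-u\,c(x)}.
\]
By~\eqref{eq:shift},
\[
 \|L(\theta_{x,t},\theta)\|_{N+1}\leq\int_0^t\frac{c(x)\,\dd u}{1-u\,c(x)}=-\log\bigl(1-t\,c(x)\bigr).
\]
This closes the induction. The theorem follows from~\eqref{eq:dg} and~\eqref{eq:induction} with $t=1$ and $N\to\infty$.
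\end{proof}

To see that the theorem is sharp, let $\X=\{x,x',y,y'\}$. Let $v=\infty$ on the pairs $(y,y)$, $(y,y')$, $(y',y')$, $(x,y)$, $(x',y')$ and their transposes, and $v=0$ otherwise. Take $\rho=p\delta_y+q\delta_{y'}$, so that $c(x)=p$, $c(x')=q$ and $\sup c=p+q$. At most one particle is present, hence
\[
 \Xi(\theta)/\Xi(1)=1-p\bigl(1-\theta(y)\bigr)-q\bigl(1-\theta(y')\bigr).
\]
By~\eqref{eq:mayer}, $\bar d(x;\rho)=-\log(1-p)$ and $\bar g(x,\dots,x;\rho)=(1-p)^{1-s}$, which are the bounds of the theorem. Furthermore
\[
 \bar g(x,x';\rho)=1+\frac p{1-p}\cdot\frac q{1-q},
\]
and this exceeds $1/(1-c(x'))$ as soon as $p>1/2$ and $q>0$.

For the tree-graph inequality, bounding the two terms of Proposition~\ref{prop:rec} separately would cost a factor $2$ per vertex. We avoid it by treating each coefficient as a function of $\theta$. For bounded $\phi:\Theta\to\R$ let
\[
 \langle\phi\rangle=\sup\phi_++\sup\phi_-.
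\]
This is the length of the smallest interval that contains $0$ and all values of $\phi$. It is a norm that dominates $\sup|\phi|$, and $\langle1\rangle=1$.

\begin{lemma}\label{lem:osc}
We have $\langle\phi\phi'\rangle\leq\langle\phi\rangle\langle\phi'\rangle$ and $\langle\phi(1)-\phi\rangle\leq\langle\phi\rangle$. For $y\in\X$ and $\theta'\in\Theta$, the function $\theta\mapsto\theta(y)\phi(\theta'\theta)$ has norm at most $\langle\phi\rangle$.
\end{lemma}

\begin{proof}
Let $[-q,p]$ and $[-q',p']$ be the intervals belonging to $\phi$ and $\phi'$. Then
\[
 \langle\phi\phi'\rangle\leq\max(pp',qq')+\max(pq',qp')\leq(p+q)(p'+q').
\]
The function $\phi(1)-\phi$ vanishes at $\theta=1$, so its norm is $\sup\phi-\inf\phi\leq p+q$. The last function takes its values in $[-q,p]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tree}]
Let $\tau^x$ be the series with coefficients $\tau^x_0=0$ and $\tau^x_n(\vect y)=\sum_{T\in\mathcal T^*_{n+1}}|w(T;x,\vect y)|$. Splitting a tree at the neighbor of the vertex $1$ gives
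\begin{equation}\label{eq:tau}
 \tau^x=\int_\X|f(x,y)|\,\e^{\tau^y}\rho(\dd y).
\end{equation}
We claim that
\begin{equation}\label{eq:claim}
 \bigl\langle L(\theta_x,\cdot)_n(\vect y)\bigr\rangle\leq\tau^x_n(\vect y)\qquad(x\in\X,\ \vect y\in\X^n).
\end{equation}
For $n=0$ both sides vanish. Suppose the claim holds in all orders below $n$. A coefficient of an exponential is a sum, over set partitions, of products of coefficients of the exponent. Submultiplicativity therefore gives
\[
 \bigl\langle(\e^{L(\theta_y,\cdot)})_{n-1}\bigr\rangle\leq(\e^{\tau^y})_{n-1}
\]
pointwise on $\X^{n-1}$. The definition of $W_{x,1}$, the last part of Lemma~\ref{lem:osc} and~\eqref{eq:tau} now yield
\[
 \bigl\langle W_{x,1}(\cdot)_n(\vect y)\bigr\rangle\leq\sum_{j=1}^n|f(x,y_j)|\,(\e^{\tau^{y_j}})_{n-1}(\vect y_{[n]\setminus\{j\}})=\tau_n^x(\vect y).
\]
Since $L(\theta_x,\theta)=W_{x,1}(1)-W_{x,1}(\theta)$, the second inequality of the lemma gives~\eqref{eq:claim} in order $n$.

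Evaluating at $\theta=0$ and using~\eqref{eq:dg} proves~\eqref{eq:tree}. Under condition~\eqref{eq:kp}, equations~\eqref{eq:shift} and~\eqref{eq:tau} give $\|\tau^x\|_N\leq a(x)$ by induction on $N$. Hence $\|L(\theta_x,\theta)\|_N\leq a(x)$ for all $N$ and $\theta\in\Theta$. The bounds on $\bar d$ and $\bar g$ follow from~\eqref{eq:dg}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:attractive}]
We switch on the repulsion before the attraction; compare He's extension~\cite{he} of~\cite{mp} to locally stable potentials. Redefine
\[
 \theta_{x,t}(y)=\begin{cases}1-t\,(1-\e^{-v_+(x,y)}),&0\leq t\leq1,\\ \e^{-v_+(x,y)}+(t-1)(\e^{v_-(x,y)}-1),&1\leq t\leq2,\end{cases}
\]
so that $\theta_{x,2}=\e^{-v(x,\cdot)}=\theta_x$. The proof of Proposition~\ref{prop:rec} gives $L(\theta_x,\theta)=W_{x,2}(1)-W_{x,2}(\theta)$, with $-\partial_u\theta_{x,u}(y)$ in place of $|f(x,y)|$ in the definition of $W$.

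Put $\hat\theta_x(y)=\e^{v_-(x,y)}$ if $v(x,y)<\infty$, and $\hat\theta_x(y)=0$ otherwise. Let $\Theta_x$ consist of the measurable $\theta\geq0$ such that $\theta\leq\hat\theta_{x_1}\cdots\hat\theta_{x_k}$ for some $k\geq0$ and some points with $H(x,x_1,\dots,x_k)<\infty$. It contains $0$ and $1$. Let $\theta\in\Theta_x$ and suppose $\partial_u\theta_{x,u}(y)\,\theta(y)\neq0$.
\begin{itemize}
\item If $u<1$, then $H(y,x_1,\dots,x_k)<\infty$ and $\theta_{x,u}\theta\leq\theta$.
\item If $u>1$, then $v(x,y)<0$, so $H(y,x,x_1,\dots,x_k)<\infty$. Moreover $\theta_{x,u}\theta\leq\hat\theta_x\theta$.
\end{itemize}
In both cases it follows that
\[
 \theta_{x,u}\theta\in\Theta_y,\qquad|\partial_u\theta_{x,u}(y)|\,\theta(y)\leq(1-\e^{-|v(x,y)|})\,\e^{B(y)}.
\]
The factor $\partial_u\theta_{x,u}(y)$ does not depend on $\theta$, and it vanishes on one of the intervals $(0,1)$, $(1,2)$. So the induction for~\eqref{eq:claim} goes through with the new edge weights, the norm of $L(\theta_x,\cdot)_n(\vect y)$ being taken over $\Theta_x$. In~\eqref{eq:dg}, either $H(x_1,\dots,x_s)=\infty$ and $g=0$, or $\theta_{x_1}\cdots\theta_{x_{i-1}}\in\Theta_{x_i}$ for all $i$. We conclude as before.
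\end{proof}

\section{Homogeneous systems and activity expansions}\label{sec:homogeneous}

We use three standard facts~\cite[Chapter 4]{ruelle}. The series $\log\Xi_z(\theta)$ has coefficients $\varphi_n^{\mathsf T}(\vect y)\prod_i\theta(y_i)$. The series $\Xi_z(\theta_x)/\Xi_z(1)$ has coefficients $\varphi^{\mathsf T}_{n+1}(x,\vect y)$. For $v\geq0$ the signs alternate: $(-1)^{n-1}\varphi_n^{\mathsf T}\geq0$. A representation like the following one, derived there by splitting trees, underlies the bounds in~\cite{rt,nf}.

\begin{lemma}\label{lem:h}
For every homogeneous system there is a power series $h(r)=\sum_{n\geq0}h_nr^n$ with $h_0=C$ and $h_n\geq0$ such that
\[
 \rho(z)=\frac z{1+z\,h(-z)},\qquad\RM\,h(\RM)\leq1.
\]
If $h_2=0$, then $h$ is constant.
\end{lemma}

\begin{proof}
Fix $x$ and take the activity $z\lambda$. Then
\[
 \log\frac{\Xi_{z\lambda}(\theta_y\theta_{x,t})}{\Xi_{z\lambda}(\theta_y)}=\sum_{n\geq1}a_n(t,y)(-z)^n
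\]
with
\[
 a_n(t,y)=\frac1{n!}\int_{\X^n}|\varphi_n^{\mathsf T}(\vect y)|\prod_{i=1}^n\theta_y(y_i)\Bigl(1-\prod_{i=1}^n\theta_{x,t}(y_i)\Bigr)\lambda^n(\dd\vect y)\geq0.
\]
Bound each connected graph by one of its spanning trees, and the last bracket by $\sum_it|f(x,y_i)|$. This gives $a_n(t,y)\leq K_n\,a_1(t,y)\leq K_nC$ with finite constants $K_n$. We may therefore define the formal power series
\[
 h(r)=\int_0^1\dd t\int_\X|f(x,y)|\exp\Bigl(\sum_{n\geq1}a_n(t,y)r^n\Bigr)\lambda(\dd y).
\]
It has non-negative coefficients and $h_0=C$. If $h_2=0$, then $a_1$ vanishes almost everywhere with respect to $\dd t\,|f(x,y)|\lambda(\dd y)$. Then so does every $a_n$, and $h=C$.

By homogeneity, $\Xi_{z\lambda}(\theta_y)/\Xi_{z\lambda}(1)=\rho(z)/z$ for every $y$. Integrating~\eqref{eq:derivative} with $\theta=1$ over $[0,1]$ and dividing by $\Xi_z(1)$ thus gives
\[
 1-\rho(z)/z=\rho(z)\,h(-z),
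\]
which is the formula for $\rho(z)$. Consequently $-\rho(-r)/r=\sum_{k\geq0}(rh(r))^k$. All coefficients are non-negative, so this identity holds in $[0,\infty]$ for every $r>0$. Hence $rh(r)<1$ for $r<\RM$, and we let $r\uparrow\RM$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:conj}]
Theorem~\ref{thm:main} gives $\Rv\geq1/(2C)$. Write $R=\RM$. For $0<z<R$, Lemma~\ref{lem:h} gives $1/z\geq h(R)$, hence
\[
 \frac1{\rho(z)}=\frac1z+h(-z)\geq\sum_{n\geq0}h_n\bigl(R^n+(-z)^n\bigr)\geq2C+h_2R^2.
\]
So $\rM\leq1/(2C)$, with strict inequality if $h_2>0$. If $h_2=0$, then $\rho(z)=z/(1+Cz)$. By~\eqref{eq:mayer} the inverse series is $z=\rho\,\e^{-d(\rho)}$. Thus $d(\rho)=\log(1-C\rho)$ and $\Rv=1/C>\rM$.
\end{proof}

In the next proof $T(r)=\sum_{n\geq1}n^{n-1}r^n/n!$ is the tree function. It solves $T=r\e^T$ and extends analytically to $\mathbb C\setminus[1/\e,\infty)$, with $T(r)\to1$ and $|T'(r)|\to\infty$ as $r\to1/\e$.

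\begin{proof}[Proof of Theorem~\ref{thm:radii}]
(a) Rescale space so that $C=1$, and view $f$ as a function on $\R^\nu$. The sharp Young inequality~\cite[Theorem 4.2]{liebloss} with all three exponents equal to $3/2$ gives, for the convolution powers with $k\geq3$,
\[
 |f|^{*k}(0)\leq\sup|f|^{*3}\leq(3/4)^{\nu/2}\,\|f\|_{3/2}^3\leq(3/4)^{\nu/2}.
\]
A connected graph that is not a tree has a connected spanning subgraph with exactly one cycle. Since $|f|\leq1$, its weight, integrated over all vertices but one, is at most $(3/4)^{\nu/2}$ in modulus. Hence only trees survive as $\nu\to\infty$: uniformly in $v$, each coefficient of $-\rho(-r)/r$ converges to that of $\e^{T(r)}$. Therefore each coefficient of $rh(r)$ converges to that of
\[
 1-\e^{-T(r)}=\sum_{n\geq1}\frac{(n-1)^{n-1}}{n!}\,r^n.
\]
This series diverges at $r=1/2$. So $\frac12h(\frac12)>1$ for all large $\nu$ and all $v$, and Lemma~\ref{lem:h} gives $\RM<1/2\leq\Rv$.

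(b) Let $\X=\{+,-\}$ with counting measure, $v(+,-)=\infty$ and $v(+,+)=v(-,-)=0$. This is a Widom-Rowlinson mixture in a single cell. Here $C=1$, the partition function is $2\e^z-1$, and
\[
 \rho(z)=\frac z{2-\e^{-z}},\qquad\RM=\log2.
\]
Near the origin the inverse function is
\begin{equation}\label{eq:wr}
 \rho\,\e^{-d(\rho)}=2\rho-T\bigl(\rho\,\e^{-2\rho}\bigr).
\end{equation}
For $0<\gamma<\pi$ put $\rho_\gamma=\frac{\gamma}{2\sin\gamma}\e^{\mathrm i\gamma}$. Then $\rho_\gamma\e^{-2\rho_\gamma}=\frac\gamma{2\sin\gamma}\e^{-\gamma\cot\gamma}$ is real. It tends to $1/(2\e)$ as $\gamma\to0$ and equals $0.371\ldots>1/\e$ at $\gamma=1.14$. So it equals $1/\e$ for some $\gamma<1.14$, and then $|\rho_\gamma|<0.628$.

For $\rho=t\rho_\gamma$ with $0<t<1$, the number $\rho\,\e^{-2\rho}$ has argument $(1-t)\gamma$ and avoids the cut. Hence the right side of~\eqref{eq:wr} is analytic along this segment. Since $\rho_\gamma\neq1/2$, its derivative is unbounded as $t\to1$. It follows that $\Rv\leq|\rho_\gamma|<0.63$.
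\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:compare}]
Put $c=C\rho$. Keeping only the lowest-order terms in the hypothesis of~\cite[Theorem 3]{jansen} for $s=1,2$, we find $m(x)\geq1$, $c<1$ and
\[
 m(x_1,x_2)\geq\frac{\e^{-v(x_1-x_2)}}{1-c}\Bigl(1+\rho\int_{\R^\nu}|f(x_1-y)|\,m(x_2,y)\,\dd y\Bigr).
\]
Let $E=\e^{-v}$ and $A\phi=\frac\rho{1-c}E\cdot(|f|*\phi)$. The operator $A$ preserves even functions, so iteration gives $m(x_1,x_2)\geq M(x_1-x_2)$ with $M=\sum_{n\geq0}A^nE$. Thus $M$ is finite, $M\geq E$ and $AM\leq M$. The Schur test with the function $M/\sqrt E$ on $\{E>0\}$ shows that the symmetric kernel
\[
 \frac\rho{1-c}\sqrt{E(x)}\,|f(x-y)|\sqrt{E(y)}
\]
has norm at most $1$ on $L^2(\R^\nu)$. Test it on the indicator of a cube $\Lambda$ and use $\sqrt{E(x)E(y)}\geq1-|f(x)|-|f(y)|$. This gives
\[
 \frac\rho{1-c}\Bigl(\int_{\Lambda^2}|f(x-y)|\,\dd x\,\dd y-2C^2\Bigr)\leq|\Lambda|.
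\]
Dividing by $|\Lambda|$ and letting $\Lambda\uparrow\R^\nu$ yields $c/(1-c)\leq1$.
\end{proof}

\appendix

\section{Gibbs measures with prescribed density}\label{app:gibbs}

In~\cite{jansen} the series $g$ are identified with correlation functions under an extra condition that makes the activity expansions converge. The existence of a Gibbs measure without that condition is left open there. Under our criteria no such condition is needed.

Let $\X$ be a complete separable metric space and $v\geq0$. A simple point process $\eta$ is a Gibbs process at activity $z$ if it satisfies the Georgii-Nguyen-Zessin equation
\begin{equation}\label{eq:gnz}
 \mathsf E\Bigl[\sum_{x\in\eta}F(x,\eta\setminus\{x\})\Bigr]=\int_\X\mathsf E\Bigl[F(x,\eta)\prod_{y\in\eta}\theta_x(y)\Bigr]z(\dd x)
\end{equation}
for all measurable $F\geq0$.

\begin{prop}
Let $\rho$ be a diffuse measure that satisfies~\eqref{eq:half} or~\eqref{eq:kp}; in the first case put $a=\log2$. Suppose that $\mu=\e^a\rho$ is finite on bounded sets. Then there is a Gibbs process at activity $z(\dd x)=\e^{-d(x;\rho)}\rho(\dd x)$ with intensity measure $\rho$ and factorial moment measures $g(\cdot;\rho)\,\rho^s$.
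\end{prop}

\begin{proof}
The restriction $\rho_\Lambda$ of $\rho$ to a ball $\Lambda$ satisfies the same condition as $\rho$. Put $z_\Lambda=\e^{-d(\cdot;\rho_\Lambda)}\rho_\Lambda\leq\mu$. Since $\bar d\leq a$, we have $\|\Xi(\theta)\|_N\leq\e^{\mu(\Lambda)}$ at $\rho_\Lambda$, for all $N$ and $\theta\in\Theta$. So~\eqref{eq:mayer}, multiplied by $\Xi(1)$, is an identity between absolutely convergent series. It says that the finite-volume Gibbs measure $\mathsf P_\Lambda$ at activity $z_\Lambda$ has factorial moment measures $g(\cdot;\rho_\Lambda)\rho_\Lambda^s$.

Let $\Lambda\uparrow\X$. By dominated convergence, $d(\cdot;\rho_\Lambda)\to d(\cdot;\rho)$ and $g(\cdot;\rho_\Lambda)\to g(\cdot;\rho)$ pointwise. The Janossy densities of $\mathsf P_\Lambda$ in a bounded set $A\subset\Lambda$, with respect to $\rho^s$, are
\[
 \sum_{n=0}^\infty\frac{(-1)^n}{n!}\int_{A^n}g(x_1,\dots,x_s,\vect y;\rho_\Lambda)\,\rho^n(\dd\vect y).
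\]
They converge pointwise and are bounded by $\e^{\mu(A)}\prod_i\e^{a(x_i)}$. The limits form a consistent family of probability laws. They define a point process $\mathsf P$ with the stated factorial moment measures. Expectations converge for all local functions that grow at most exponentially in the number of points.

By a monotone class argument it suffices to check~\eqref{eq:gnz} for bounded $F$ that vanish for $x\notin A$ and depend on $\eta$ only through $\eta\cap A$. The equation holds for $\mathsf P_\Lambda$ and $z_\Lambda$, and its left side converges. On the right side, restrict the product to the points in a ball $A'$. This changes the expectation by at most $\sup|F|\int_{\X\setminus A'}|f(x,y)|\rho(\dd y)$, both for $\mathsf P$ and for every $\mathsf P_\Lambda$. The error tends to $0$ as $A'\uparrow\X$, so the expectations converge for each $x$. Dominated convergence with $z_\Lambda\leq\mu$ completes the proof.
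\end{proof}

\begin{thebibliography}{99}

\bibitem{bm} D.~Brydges and D.~H.~U. Marchetti, \emph{On the virial series for a gas of particles with uniformly repulsive pairwise interaction}, arXiv:1403.1621.

\bibitem{groeneveld} J.~Groeneveld, \emph{Estimation methods for Mayer's graphical expansions}, doctoral thesis, Amsterdam, 1967.

\bibitem{he} Q.~He, \emph{Analyticity for locally stable hard-core gases via recursion}, arXiv:2405.04451.

\bibitem{jansen} S.~Jansen, \emph{Revisiting Groeneveld's approach to the virial expansion}, J. Math. Phys. \textbf{62} (2021). Numbering as in arXiv:2009.09211.

\bibitem{jkt} S.~Jansen, T.~Kuna and D.~Tsagkarogiannis, \emph{Virial inversion and density functionals}, J. Funct. Anal. \textbf{284} (2023).

\bibitem{kp} R.~Koteck\'y and D.~Preiss, \emph{Cluster expansion for abstract polymer models}, Comm. Math. Phys. \textbf{103} (1986), 491--498.

\bibitem{lp} J.~L. Lebowitz and O.~Penrose, \emph{Convergence of virial expansions}, J. Math. Phys. \textbf{5} (1964), 841--847.

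\bibitem{liebloss} E.~H. Lieb and M.~Loss, \emph{Analysis}, 2nd ed., American Mathematical Society, 2001.

\bibitem{meeron} E.~Meeron, \emph{Bounds, successive approximations, and thermodynamic limits for distribution functions, and the question of phase transitions for classical systems with non-negative interactions}, Phys. Rev. Lett. \textbf{25} (1970), 152--155.

\bibitem{mp} M.~Michelen and W.~Perkins, \emph{Analyticity for classical gasses via recursion}, Comm. Math. Phys. \textbf{399} (2023); arXiv:2008.00972.

\bibitem{nf} T.~X. Nguyen and R.~Fern\'andez, \emph{Convergence of cluster and virial expansions for repulsive classical gases}, J. Stat. Phys. \textbf{179} (2020); arXiv:1909.13257.

\bibitem{penrose} O.~Penrose, \emph{Convergence of fugacity expansions for classical systems}, in: Statistical Mechanics: Foundations and Applications (T.~A. Bak, ed.), Benjamin, 1967.

\bibitem{procacci} A.~Procacci, \emph{Cluster expansion methods in rigorous statistical mechanics}, arXiv:2308.06380.

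\bibitem{rt} S.~Ramawadh and S.~J. Tate, \emph{Virial expansion bounds through tree partition schemes}, arXiv:1501.00509.

\bibitem{ruelle} D.~Ruelle, \emph{Statistical Mechanics: Rigorous Results}, Benjamin, 1969.

\bibitem{scola} G.~Scola, \emph{New convergence bound for the cluster expansion in canonical ensemble}, arXiv:2603.25592.

\bibitem{stell} G.~Stell, \emph{Cluster expansions for classical systems in equilibrium}, in: The Equilibrium Theory of Classical Fluids (H.~L. Frisch and J.~L. Lebowitz, eds.), Benjamin, 1964.

\bibitem{ueltschi} D.~Ueltschi, \emph{Cluster expansions and correlation functions}, Mosc. Math. J. \textbf{4} (2004), 511--522.

\end{thebibliography}

\end{document}
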